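\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gk}{\mathfrak k}
\newcommand{\gM}{\mathfrak M}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\Large\bf Symplectic resolutions of exceptional type\\[1mm]
and their contraction loci}
\end{center}
\begin{center}
Claude\\
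Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Birational contractions of hyperk\"ahler manifolds are modelled locally on
conical symplectic resolutions. We construct five infinite series of such
resolutions, of dimension $4$, $14$, $20$, $32$ and $56$, with Hamiltonian
actions of $SL_2$, $Sp_6$, $SL_6$, $Spin_{12}$ and $E_7$. We determine their
Betti numbers, ample cones and MBM classes. All but finitely many singularities
of the last series are shown to be different from linear quotients, toric
hyperk\"ahler varieties, quiver varieties, and slices in nilpotent orbit
closures and affine Grassmannians.
\end{abstract}

\tableofcontents

\section{Introduction}

Which subvarieties of a holomorphic symplectic manifold can be contracted, and
what singularities does one get? For surfaces the answer is the ADE list. For
hyperk\"ahler manifolds of K3${}^{[n]}$ type the question was raised by Hassett
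and Tschinkel \cite{HT}. The extremal rays were found by Bayer and Macr\`i
\cite{BM}. Amerik and Verbitsky \cite{AV2} described the contraction loci in low
dimension, using the deformation-invariant notion of an MBM class \cite{AV1}.
The singularities of moduli spaces of sheaves on a K3 surface are quiver
varieties (see \cite{AS}).

The question is local, and it makes sense without reference to a deformation
type. Kaledin conjectured that every symplectic singularity is a cone. Namikawa
and Odaka \cite{NO} proved this for contractions of projective hyperk\"ahler
manifolds. One thus wants to know all conical symplectic resolutions. A
classification of compact hyperk\"ahler manifolds with $b_2\geq 5$ has been
announced \cite{EM}, but there is no such list in the local case. The standard
sources of examples are linear quotients, toric hyperk\"ahler varieties, quiver
varieties, and transversal slices in nilpotent orbit closures and in affine
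Grassmannians \cite{BLPW}. Further symplectic singularities were found in
\cite{BBFJLS}, \cite{BLSS}, \cite{HKLS}, and a large supply is given by the
Coulomb branches of \cite{BFN}. Most symplectic singularities, however, have no
symplectic resolution.

In this note we attach an infinite series of conical symplectic resolutions
$Y\to X$ to each of the five exceptional Lie algebras. The members of a series
are indexed by their second Betti number $g\geq 1$. For $g\geq 2$, the variety
$X$ has transversal singularities of type $D_{g+1}$ along the closure of a
nilpotent orbit, and the MBM classes of $Y$ form a root system of type $B_g$.
There is a Hamiltonian torus action on $Y$ with finitely many fixed points, as
required in the theory of \cite{BLPW}. The precise statement is
Theorem~\ref{main}. For the series attached to $E_8$ and $g\geq 9$, we prove that
$X$ comes from none of the five standard sources (Theorem~\ref{new}).

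The construction starts from a symplectic vector space $V$ with Freudenthal's
quartic form $c$. The Hamiltonian flow of $\sqrt c$ is periodic. Since the square
root is two-valued, this flow is not an action of $\C^*$. It is an action of the
family of groups $\alpha^2-c\beta^2=1$. The same family acts on the surface
$x^2-cy^2=p(c)$, for any polynomial $p$, and we take the Hamiltonian reduction
of the product. For general $p$ the result is smooth: near $c=0$ nothing has
changed, and away from $c=0$ the action on $V$ is free. For $p=c^g$ it is a
cone. The point to check is that these varieties form a flat family whose
special member has symplectic singularities. This is not automatic, because the
group at $c=0$ is not reductive. We check it on the algebra of covariants, which
turns out to be a hypersurface. A theorem of Namikawa then converts the
smoothing into a resolution.

For an honest circle action this operation is the modification of Dancer and
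Swann \cite{DS}. Our family of groups is the universal centralizer of $SL_2$, and
the idea of gluing along universal centralizers comes from the theory of Coulomb
branches \cite{BFN}, \cite{Te}. For the representation
$\C^2\otimes\C^2\otimes\C^2$ the analogous cones should be those of \cite{HM}.
We expect that in the three simply laced cases $X$ is the Coulomb branch of a
quiver with $g$ loops. We neither prove nor use this, and we know of no earlier
proof that such Coulomb branches can be resolved for all $g$.

The results are local. They do not produce new compact hyperk\"ahler manifolds,
and they fall short of a classification of local models.

\section{Conical symplectic resolutions}

This section collects the results of Namikawa which we need. All varieties are
over $\C$.

\subsection{Symplectic singularities}

\begin{definition}[\cite{Be}]
A normal variety is {\bf symplectic} if its smooth locus has a holomorphic
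symplectic form which extends to a regular $2$-form on a resolution. The
resolution is {\bf symplectic} if the extension is nondegenerate. An affine
symplectic variety $X$ is {\bf conical} if $\C[X]$ is graded in non-negative
degrees, with $\C[X]_0=\C$, and the form is homogeneous of positive weight.
\end{definition}

In this paper the weight is always $2$, and all resolutions are projective.

\begin{theorem}[{\cite[Theorem 6]{N1}}]\label{ratgor}
A normal variety is symplectic if and only if it has rational Gorenstein
singularities and its smooth locus has a holomorphic symplectic form.
\end{theorem}

By the {\bf strata} of a symplectic variety we mean those obtained by taking
singular loci repeatedly. They are its symplectic leaves \cite{Ka}.

\subsection{Poisson deformations}

\begin{theorem}[{\cite[Corollary 5.6]{N2}}]\label{smoothing}
A conical symplectic variety has a symplectic resolution if and only if it has a
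smoothing by a Poisson deformation.
\end{theorem}

Let $Y\to X$ be a symplectic resolution of a conical variety, and put
$H=H^2(Y,\C)$. Along a stratum of codimension two, $X$ has a transversal ADE
singularity, and the fundamental group of the stratum acts on the Dynkin diagram.
The orbits of this action correspond to the exceptional divisors over the stratum.

\begin{definition}
The {\bf Weyl group} $W$ of $X$ is the product, over the strata of codimension
two, of the monodromy-invariant subgroups of the corresponding ADE Weyl groups.
It acts on $H$. On the span of the exceptional divisors this action is the
reflection representation.
\end{definition}

\begin{theorem}[\cite{N2}, \cite{N3}, \cite{N4}; see also \cite{Lo}]\label{universal}
There are $\C^*$-equivariant Poisson deformations $\cY\to H$ of $Y$ and
$\cX^{u}\to H/W$ of $X$, where $H$ has weight $2$, with the following properties.
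\begin{description}
\item[(a)] The space $\cX^u$ is an affine cone. There is a projective equivariant
morphism $\cY\to\cX^u$ which is a symplectic resolution on each fiber. The family
$\cY\to H$ is smooth and topologically trivial.
\item[(b)] Any graded Poisson deformation of $X$ over a positively graded base is
the pullback of $\cX^u$ under an equivariant map to $H/W$.
\item[(c)] The points of $H$ over which the fiber of $\cX^u$ is singular form a
finite union of rational hyperplanes, which includes the mirrors of $W$. The real
chambers of this arrangement are the $W$-translates of the ample cones of the
symplectic resolutions of $X$, with one $W$-orbit for each resolution.
\end{description}
\end{theorem}

\begin{remark}\label{pure}
The smooth variety $\cY$ retracts to the projective fiber over the vertex.
Therefore its cohomology is pure. By (a), the same holds for each fiber $\cY_t$.
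\end{remark}

\subsection{MBM classes}

The following is the local counterpart of the definition in \cite{AV1}.

\begin{definition}
A nonzero class $a\in H_2(Y,\Q)$ is {\bf MBM} if the fiber $\cY_t$ contains a
compact curve for general $t\in a^\perp$. The union of these curves is the
{\bf MBM locus} of $a$.
\end{definition}

Thus the MBM classes are the equations of the hyperplanes in
Theorem~\ref{universal}\,(c).

\section{Freudenthal's quartics}

\subsection{Five symplectic representations}

The highest root of a simple Lie algebra $\mathfrak g$ defines a grading
$\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$. Put
$V=\mathfrak g_1$ and $\gk=[\mathfrak g_0,\mathfrak g_0]$. Let $K$ be the simply
connected group with Lie algebra $\gk$, let $\Omega\subset\PP(V)$ be its closed
orbit, and let $\hat\Omega\subset V$ be the cone over $\Omega$. For exceptional
$\mathfrak g$ one obtains the following table.
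\[
\begin{array}{c|c|c|c|c}
\mathfrak g & K & V & \Omega & \dim V=2N\\ \hline
G_2 & SL_2 & \Sym^3\C^2 & \PP^1 & 4\\
F_4 & Sp_6 & \Lambda^3_0\C^6 & LG(3,6) & 14\\
E_6 & SL_6 & \Lambda^3\C^6 & Gr(3,6) & 20\\
E_7 & Spin_{12} & \text{half-spin} & OG(6,12) & 32\\
E_8 & E_7 & \C^{56} & E_7/P_7 & 56
\end{array}
\]
From now on we fix one of its rows.

\begin{theorem}[Freudenthal; see \cite{LM1}, \cite{Cl}]\label{freud}
The representation $V$ has no zero weight. It has an invariant symplectic form
$\omega$, for which $\hat\Omega$ is Lagrangian, and an invariant quartic form $c$
such that
\[
c(v_++v_-)=\omega(v_+,v_-)^2\qquad\text{for all } v_\pm\in\hat\Omega .
\]
Every $v$ with $c(v)\neq0$ is such a sum. The group $K$ acts transitively on
\[
R=\{([v_+],[v_-])\in\Omega\times\Omega\ \mid\ \omega(v_+,v_-)\neq0\}.
\]
The stabilizer of a point is a Levi subgroup. The center of its Lie algebra is
spanned by an element $h$ with eigenvalues $3,1,-1,-3$ on $V$, and the eigenspaces
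for $\pm3$ are $\C v_\pm$.
\end{theorem}

\begin{remark}\label{bigcell}
The variety $R$ is affine. Its projection to $\Omega$ is Zariski locally trivial,
and the fiber is the big Schubert cell $\C^{N-1}$.
\end{remark}

\subsection{The Hamiltonian flow of the quartic}

Define a cubic map $t:V\to V$ by $dc=2\omega(t(v),\cdot)$. We choose the sign of
the Poisson bracket so that $\{c,\cdot\}$ is the vector field $2t$. Let
$\mu:V\to\gk^*\cong\gk$ be the moment map, so that $\mu(v)$ is proportional to
$\eta\mapsto\omega(\eta v,v)$. We also put
\[
\nu=v\otimes t-t\otimes v,\qquad \tau=t\otimes t-c\,v\otimes v .
\]

\begin{definition}
Let $J=\{(\alpha,\beta,z)\mid\alpha^2-z\beta^2=1\}$. This is a smooth commutative
group scheme over the $z$-line, the group law being the multiplication of the
expressions $\alpha+\beta\sqrt z$. Its fibers over $z\neq0$ are isomorphic
to $\C^*$.
\end{definition}

\begin{lemma}\label{flow}
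\begin{description}
\item[(a)] For $v_\pm\in\hat\Omega$ and $m=\omega(v_+,v_-)$, one has
$t(v_++v_-)=m(v_+-v_-)$.
\item[(b)] The formula $(\alpha,\beta)\cdot v=\alpha v+\beta t(v)$ defines an
action of $J$ on the fibers of $c:V\to\C$. The derivative of $t$ along the vector
field $t$ is $c(v)v$.
\item[(c)] The maps $\mu$, $\nu$, $\tau$ are $J$-invariant. The components of
$\nu$ and $\tau$ are polynomials in $c$ and the components of $\mu$.
\end{description}
\end{lemma}

\begin{proof}
Since $\hat\Omega$ is a Lagrangian cone, $\omega(v_\pm,dv_\pm)=0$. Hence
$dm=\omega(v_+-v_-,dv_++dv_-)$. The addition map
$\hat\Omega\times\hat\Omega\to V$ is dominant and $dc=2m\,dm$. This gives (a) at
a general point, and therefore everywhere.

By (a), the element $(\alpha,\beta)$ multiplies $v_\pm$ by $\alpha\pm\beta m$.
These two numbers are inverse to each other, so $m$ is preserved and
\[
t(\alpha v+\beta t(v))=\alpha t(v)+\beta c(v)v .
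\]
The group law is respected where $c\neq0$, and all these identities extend to
$c=0$ by continuity. Differentiating the last one at $(1,0)$ finishes the proof
of (b).

For $\eta\in\gk$ we have $\omega(\eta v,v)=2\omega(\eta v_+,v_-)$. Thus $\mu(v)$
is $J$-invariant, and it is fixed by the stabilizer of $([v_+],[v_-])$. It is
nonzero when $m\ne0$, as one sees by taking $\eta=h$. After rescaling the
identification $\gk^*\cong\gk$ we get $\mu(v)=mh$.

Identify $V\otimes V$ with $\End V$ by $a\otimes b\mapsto\omega(b,\cdot)a$. The
projectors to the extreme eigenspaces of $h$ are $\pi_+=-v_+\otimes v_-/m$ and
$\pi_-=v_-\otimes v_+/m$. They satisfy $\pi_++\pi_-=(h^2-1)/8$ and
$\pi_+-\pi_-=h(h^2-1)/24$. So
\[
\nu=2m^2(\pi_++\pi_-)=\tfrac14(\mu^2-c),\qquad
\tau=2m^3(\pi_+-\pi_-)=\tfrac1{12}\,\mu(\mu^2-c). \qedhere
\]
\end{proof}

\subsection{Covariants}

Let $U\subset K$ be a maximal unipotent subgroup, normalized by a maximal torus
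$T$. Taking $U$-invariants is an exact functor on rational $K$-modules.

\begin{theorem}[\cite{Po}; see also {\cite[Theorem D.5]{Ti}}]\label{transfer}
Let $A$ be a commutative algebra with a rational action of $K$, and suppose that
$A^U$ is finitely generated. Then so is $A$. If $A^U$ is a domain, is normal, or
has rational singularities, then $A$ has the same property.
\end{theorem}

Notice that the $K$-translates of generators of $A^U$ generate $A$.

\begin{theorem}[\cite{Br}; see also \cite{LM2}]\label{brion}
For $K\neq SL_2$, the algebra $\C[V]^U$ is a polynomial algebra on $c$ and four
elements $f_1,f_2,f_3,f_4$ of degrees $1,2,3,4$. Their weights are the highest
weights of $V$, $\gk$, $V$ and of the irreducible representation $\Lambda^2_0V$,
respectively.
\end{theorem}

Each of these weights occurs once in the given degree. Hence we may assume that
$f_3=f_1\circ t$, that $f_2$ is a component of $\mu$, and that $f_4$ is a
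component of $\nu$. The function
\[
n=f_3^2-cf_1^2
\]
is a component of $\tau$. Put $Q=\C[f_2,f_4,n]$.

For $K=SL_2$ the covariants of a binary cubic are classically known. They are
generated by $f_1,f_2,f_3,c$, with the single relation that $n$ is a nonzero
multiple of $f_2^3$. In this case put $Q=\C[f_2]$.

In all five cases $Q$ is a polynomial algebra of $J$-invariant functions, $n$ is a
monomial in its generators up to a scalar, and
\begin{equation}\label{VU}
\C[V]^U=Q[c,f_1,f_3]/(f_3^2-cf_1^2-n).
\end{equation}

\section{Twisting by a surface of type $D$}

\subsection{The construction}

Fix $g\geq1$, and let $P\cong\C^g$ be the space of polynomials
$p(z)=z^g+p_1z^{g-1}+\dots+p_g$. Consider the family of surfaces
\[
D=\{x^2-zy^2=p(z)\}\subset\C^3\times P
\]
with the fiberwise Poisson bracket
\[
\{z,x\}=2zy,\qquad\{z,y\}=2x,\qquad\{x,y\}=y^2+p'(z).
\]
This bracket is nondegenerate on the smooth locus of each fiber $D_p$. For $p=z^g$
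and $g\geq2$, the surface has a unique singular point, of type $D_{g+1}$ (with the
convention $D_3=A_3$).

Let $Z\subset V\times D$ be the hypersurface $c(v)=z$. One can solve the equation
of $D$ for $p_g$, so $Z\cong V\times\C^2\times\C^{g-1}$. The Hamiltonian vector
field of $c-z$ restricts to $2\xi$ on $Z$, where
\[
\xi(v)=t(v),\qquad \xi(x)=-cy,\qquad\xi(y)=-x,\qquad \xi(p_i)=0 .
\]

\begin{definition}
Put $A=\ker\xi\subset\C[Z]$ and $\cX=\Spec A$. We denote by $X_p$ the
scheme-theoretic fiber of $\cX$ over $p\in P$, and by $X=X(g)$ the fiber over
$p=z^g$.
\end{definition}

Being a Hamiltonian reduction, $A$ is a Poisson algebra over $\C[P]$. The group
$K$ acts on it, with moment map $\mu$. We grade $A$ by
\[
\deg v=1,\qquad\deg x=2g,\qquad\deg y=2g-2,\qquad\deg p_i=4i .
\]
The bracket then has degree $-2$.

\begin{theorem}\label{main}
For each row of the table and each $g\geq 1$, the variety $X=X(g)$ is a conical
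symplectic variety of dimension $2N$ with a Hamiltonian action of $K$, and it has a
symplectic resolution $Y\to X$. Moreover:
\begin{description}
\item[(a)] The odd Betti numbers of $Y$ vanish, and
\[
\sum_k b_{2k}(Y)q^k=1+g\,q\sum_k b_{2k}(\Omega)q^k .
\]
In particular, $b_2(Y)=g$, and the fiber over the vertex has exactly $g$
Lagrangian components.
\item[(b)] The torus $T$ has finitely many fixed points on $Y$.
\item[(c)] If $g\geq2$, the moment map identifies the singular locus of $X$ with
the closure of a nilpotent orbit in $\gk$ of dimension $2N-2$. The transversal
singularity at its general point is of type $D_{g+1}$.
\item[(d)] If $g\geq2$, the MBM classes are the multiples of the roots of a root
system of type $B_g$. The ample cone of $Y$ is a Weyl chamber, and $Y$ is the only
symplectic resolution of $X$.
\end{description}
\end{theorem}

We construct $Y$ in this section and prove (a)--(d) in the next one. The functions
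\[
w=xf_1+yf_3,\qquad w'=xf_3+cyf_1
\]
are killed by $\xi$, since $\xi(f_1)=f_3$ and $\xi(f_3)=cf_1$. Their degrees are
$2g+1$ and $2g+3$. The proof of the following proposition is given in
Section~\ref{computation}.

\begin{proposition}\label{AU}
One has
\[
A^U=Q[c,p_1,\dots,p_g,w,w']\big/\big(w'^2-cw^2-p(c)\,n\big).
\]
\end{proposition}

\begin{corollary}\label{flat}
The morphism $\cX\to P$ is flat and of finite type, with reduced irreducible fibers.
The variety $X$ is a normal cone with rational singularities.
\end{corollary}

\begin{proof}
The relation is monic in $w'$, so $A^U$ is free over $\C[P]$. As a $\C[P]$-module,
$A$ is a direct sum of copies of weight spaces of $A^U$. Hence it is flat. It is
finitely generated by Theorem~\ref{transfer}, and its generators have positive
degree.

By exactness of $U$-invariants,
\begin{equation}\label{XpU}
\C[X_p]^U=Q[c,w,w']\big/\big(w'^2-cw^2-p(c)\,n\big).
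\end{equation}
This is a domain, because $cw^2+p(c)n$ is not a square. For $p=z^g$, it is the ring
of invariants of the involution $(u,e)\mapsto(-u,-e)$ on
\[
Q[u,e,w]\big/\big((e+w)(e-w)-u^{2g-2}n\big),
\]
where $c=u^2$ and $w'=ue$. The last ring defines a normal toric hypersurface.
Therefore $\C[X]^U$ is normal and has rational singularities. It remains to apply
Theorem~\ref{transfer}.
\end{proof}

\subsection{Local structure}

We describe three open subsets of $\cX$, each after an \'etale double covering. Put
$\Sigma=\{v\in V\mid f_1(v)=0,\ f_3(v)\neq0\}$.

\begin{lemma}\label{charts}
\begin{description}
\item[(a)] The covering $s^2=p(c)$ of the open set $p(c)\neq0$ is isomorphic to
$\{(v,p,s)\in V\times P\times\C^*\mid s^2=p(c(v))\}$.
\item[(b)] The covering $u^2=c$ of the open set $c\neq0$ is a Zariski locally
trivial fibration over $R$, with fiber
$\{(u,z_+,z_-,p)\mid u\neq0,\ z_+z_-=p(u^2)\}$.
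\item[(c)] The covering $r^2=n$ of the open set $n\neq0$ is isomorphic to the fiber
product $\Sigma\times_\C D$ with respect to the maps $c$ and $z$. The deck
transformation changes the signs of $v$, $x$, $y$. The map $c:\Sigma\to\C$ is a
submersion, and it takes the value $0$.
\end{description}
These identifications respect the functions $c$ and $p_i$. Over the open sets (a)
and (b), the map $Z\to\cX$ is smooth and surjective of relative dimension one, and
$\xi$ has no zeros.
\end{lemma}

\begin{proof}
The derivation $\xi$ is $A$-linear, so its kernel commutes with flat base change.
We may therefore compute the kernel on the corresponding covering $Z'$ of an open
subset of $Z$.

(a) The pair $j=(x/s,y/s)$ is a point of $J$. The vector
$v'=j\cdot v=(xv+yt(v))/s$ is killed by $\xi$. Since $J$ acts on $V$, the map
$(v',p,s,j)$ identifies $Z'$ with the fiber product of $J$ and the variety in the
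statement. The field $\xi$ becomes a nowhere vanishing vector field along the fibers
of $J$. These fibers are connected over the dense subset $c\neq0$. So a function
killed by $\xi$ is the pullback of its restriction to the unit section.

(b) Put $v_\pm=(v\pm t(v)/u)/2$ and $z_\pm=x\pm uy$. By Theorem~\ref{freud} and
Lemma~\ref{flow}\,(a),
\[
Z'=\{(v_+,v_-,z_+,z_-,p)\mid v_\pm\in\hat\Omega,\ \ u=\omega(v_+,v_-)\neq0,\ \
z_+z_-=p(u^2)\}.
\]
The field $\xi/u$ generates the free action of $\C^*$ given by
$(\lambda v_+,\lambda^{-1}v_-,\lambda^{-1}z_+,\lambda z_-)$. Trivializing the
tautological line bundle $\C v_+$ over an open subset of $R$, we get the required
description of the quotient.

(c) Now $j=(f_3/r,f_1/r)$ is a point of $J$. The vector
$v'=j^{-1}\cdot v=(f_3v-f_1t(v))/r$ satisfies $f_1(v')=0$ and $f_3(v')=r$. The pair
$(x',y')=(w'/r,w/r)$ is obtained by multiplying $x+y\sqrt c$ by $j$, so it lies on
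$D_p$. The map $(v',x',y',p,j)$ identifies $Z'$ with the fiber product of
$\Sigma\times_\C D$ and $J$. The field $\xi$ kills $v'$, $x'$, $y'$, and we conclude
as in (a). Changing the sign of $r$ changes the signs of $v',x',y'$.

Write $f_1=\omega(e,\cdot)$. At a critical point of $c$ on the hyperplane $f_1=0$,
the vector $t(v)$ is proportional to $e$. Then $f_3(v)=\omega(e,t(v))=0$, so this
point is not in $\Sigma$. Finally, $n$ is not nilpotent modulo $c$, by \eqref{VU}.
Hence there is a vector $v$ with $c(v)=0$ and $n(v)\neq0$, and the corresponding
$v'\in\Sigma$ has $c(v')=0$.
\end{proof}

\subsection{Existence of the resolution}

\begin{proposition}\label{existence}
The Poisson bracket is nondegenerate on the smooth locus of each $X_p$. If $p$ has
simple nonzero roots, then $X_p$ is smooth. The variety $X$ is conical symplectic of
dimension $2N$, and it has a symplectic resolution.
\end{proposition}

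\begin{proof}
By Lemma~\ref{charts}\,(a), each $X_p$ has dimension $2N$. The open sets (a) and (b)
cover the complement of $B=\{c=p_g=0\}\subset\cX$. By the lemma, a point outside $B$
is smooth in its fiber $X_p$ exactly when the points of $Z$ above it project to
smooth points of $D_p$. This proves the second statement.

Near such a point, $V\times D_p$ is symplectic, and $c=z$ is a smooth hypersurface in
it, because $\xi\ne0$. The variety $X_p$ is locally the space of leaves of the
characteristic foliation of this hypersurface. So the bracket is nondegenerate there.

Now consider the open subset of $\cX$ where the map to $P$ is smooth. By flatness, it
is the union of the smooth loci of the fibers. The $N$-th power of the Poisson
bivector is a section of the relative anticanonical bundle on this manifold, and its
zeros lie in $B$. But $B$ has codimension at least two, since the fibers $X_p$ are
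irreducible and $c$ is nonzero on each of them. Thus the section has no zeros, which
is the first statement.

In particular, the canonical class of $X$ is trivial. By Corollary~\ref{flat} and
Theorem~\ref{ratgor}, $X$ is a conical symplectic variety. The family $\cX\to P$ is a
Poisson deformation of $X$ with smooth general fiber, so Theorem~\ref{smoothing}
applies.
\end{proof}

\section{MBM classes and contraction loci}

Fix a symplectic resolution $Y\to X$, and let $\kappa:P\to H/W$ be the classifying map
of $\cX$ (Theorem~\ref{universal}\,(b)).

\subsection{Betti numbers and fixed points}

\begin{proof}[Proof of Theorem~\ref{main}\,(a)]
Let $p$ have simple nonzero roots. A crepant resolution of a smooth variety is an
isomorphism, so $X_p$ is a fiber of $\cY$. It therefore has the same Betti numbers as
$Y$, and its cohomology is pure (Remark~\ref{pure}). Hence it suffices to compute the
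Hodge--Deligne polynomial $E(X_p)$. We write $\LL=E(\C)$ and compare $X_p$ with $V$
over three subsets of the $c$-line.

The fibers over $c=0$ are isomorphic, by Lemma~\ref{charts}\,(a).

Let $C=\{u\mid u\,p(u^2)\neq0\}$. Over the set $c\,p(c)\neq0$, the double coverings
$u^2=c$ of $X_p$ and of $V$ are both principal $\C^*$-bundles over $R\times C$. In both
cases the deck transformation inverts $\C^*$ and covers the free involution which
exchanges $[v_+]$ with $[v_-]$ and $u$ with $-u$. Thus these parts of $X_p$ and $V$ are
$\C^*$-fibrations over the same base, with the same local systems of cohomology of the
fibers. By the Leray spectral sequence, they have the same polynomial $E$.

Over each of the $g$ roots of $p$, both fibers are Zariski locally trivial over $R$.
For $V$ the fiber is $\C^*$, and for $X_p$ it is the pair of lines $z_+z_-=0$. The
difference is $\LL\,E(R)$. By Remark~\ref{bigcell},
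\[
E(X_p)=E(V)+g\,\LL\,E(R)=\LL^{2N}+g\,\LL^N E(\Omega).
\]
Poincar\'e duality for $X_p$ and for $\Omega$ gives the formula. Finally, $Y$ retracts
to the fiber over the vertex. This fiber is isotropic \cite{Ka}, and $b_{2N}(Y)=g$.
\end{proof}

\begin{lemma}\label{fixed}
Let $k$ be the number of distinct nonzero roots of $p$. Then $T$ has exactly
$1+k\chi(\Omega)$ fixed points on $X_p$.
\end{lemma}

\begin{proof}
By \eqref{XpU}, $\C[X_p]^K=\C[c]$. Hence the fiber $c=0$ contains a unique closed
$K$-orbit. This orbit is a single point, namely the image of the points of $Z$ with
$v=0$. In an affine $K$-variety, the orbit of a $T$-fixed point is closed. So this
fiber contains exactly one $T$-fixed point.

On the fiber $c=u^2\neq0$ we use Lemma~\ref{charts}\,(b). The vectors $z_\pm v_\pm$
define equivariant maps from this fiber to $V$, and $V^T=0$. So a fixed point has
$z_+=z_-=0$, which forces $p(u^2)=0$. The locus $z_\pm=0$ is then a copy of $R$. The
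$T$-fixed points on $R$ are the pairs of opposite extreme weight lines, and there are
$\chi(\Omega)$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,(b)]
The action of the connected group $K$ lifts to $Y$. By Lemma~\ref{fixed}, $X^T$ is the
vertex. Therefore $Y^T$ is a symplectic submanifold contained in an isotropic fiber,
and so it is finite.
\end{proof}

\subsection{The singular locus and the ample cone}

From now on $g\geq2$.

\begin{proof}[Proof of Theorem~\ref{main}\,(c)]
By Lemma~\ref{charts}\,(c), the singular locus of $X\cap\{n\neq0\}$ is nonempty of pure
codimension two, and the transversal singularity is of type $D_{g+1}$. The functions
$c,w,w'$ vanish on this locus. Let $S$ be the closure of one of its components. The
monodromy on the Dynkin diagram along $S$ becomes trivial on a double covering. An
involution of the diagram $D_{g+1}$ has at least $g$ orbits, so $Y$ has at least $g$
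exceptional divisors over $S$.

The classes of exceptional divisors are linearly independent, and $b_2(Y)=g$. Hence
there are exactly $g$ exceptional divisors, all of them lie over $S$, and they span $H$.
It also follows that the monodromy is nontrivial. Thus
\begin{equation}\label{weyl}
W=W(B_g),\quad\text{and $H$ is its reflection representation.}
\end{equation}
Since the exceptional divisors span $H$, some combination of them is relatively ample.
Every contracted curve meets this combination. So $Y\to X$ is an isomorphism outside
$S$, and $S$ is the whole singular locus.

The ideal of $S$ is $K$-invariant and contains $c,w,w'$. The algebra $\C[X]$ is generated
by the $K$-translates of these three functions and of $Q$. By Lemma~\ref{flow}\,(c),
$\C[S]$ is therefore generated by the components of $\mu$. So $\mu$ embeds $S$ into
$\gk$. Homogeneous invariant polynomials of positive degree on $\gk$ pull back to
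multiples of $c$, and thus vanish on $S$. An irreducible closed $K$-invariant subset of
the nilpotent cone is an orbit closure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,(d)]
We first show that $\kappa$ is an isomorphism. If $\kappa(p)=0$, then $X_p\cong X$, so
$\chi(X_p)=1$. The Euler characteristic equals the number of $T$-fixed points, and
Lemma~\ref{fixed} gives $p=z^g$. Thus the equivariant map $\kappa$ is finite. By
\eqref{weyl}, $H/W$ is an affine space with weights $4,8,\dots,4g$. These are also the
weights of $P$. So $\kappa$ has degree one, and it is an isomorphism.

By Proposition~\ref{existence}, the singular fibers lie over the zeros of
$p_g\cdot\operatorname{disc}(p)$. This polynomial has weight $4g+4g(g-1)=4g^2$. By
Theorem~\ref{universal}\,(c), it vanishes on the image of the mirrors of $W$. The reduced
equation of this image is the product of the squares of the $g^2$ positive roots, and it
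also has weight $4g^2$. Hence the two equations are proportional, and the arrangement of
Theorem~\ref{universal}\,(c) consists of the mirrors only. Its chambers are the Weyl
chambers, and they form a single $W$-orbit.
\end{proof}

The two components of the discriminant give the following list.

\begin{corollary}
Up to the action of $W$ and to scalars, there are two MBM classes on $Y$.
\begin{description}
\item[(a)] For the first one, $p$ has a nonzero double root. The MBM locus is a
$\PP^1$-bundle over $R$, and it is contracted to $R$.
\item[(b)] For the second one, $p$ has a simple root at $0$. The contracted variety $X_p$
is smooth outside the divisor $c=0$. Near this divisor it is analytically isomorphic to
$X(1)$.
\end{description}
\end{corollary}

\begin{proof}
In the first case, Lemma~\ref{charts} shows that the singular locus of $X_p$ is a copy of
$R$, with transversal singularities of type $A_1$. In the second case write
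$p=z\,\tilde p$, and divide $x$ and $y$ by $\sqrt{\tilde p(c)}$ for small $c$.
\end{proof}

\subsection{Comparison with the standard examples}

\begin{theorem}\label{new}
Let $K=E_7$ and $g\geq9$. Then the germ of $X(g)$ at the vertex, even after multiplication
by a smooth germ, is not isomorphic to a germ of any of the following:
\begin{description}
\item[(a)] a quotient of a vector space by a finite group;
\item[(b)] a toric hyperk\"ahler variety;
\item[(c)] the closure of a $G(\C[[t]])$-orbit in an affine Grassmannian;
\item[(d)] the closure of a nilpotent orbit in a semisimple Lie algebra;
\item[(e)] a Nakajima quiver variety.
\end{description}
\end{theorem}

\begin{proof}
By Theorem~\ref{main}\,(c), the singular locus of our germ is irreducible, with
transversal type $D_{g+1}$. The same statement shows that one of the strata of $X$ has
closure $M$, the closure of the minimal nilpotent orbit of $E_7$. The variety $M$ is a
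normal isolated singularity of dimension $34$ and embedding dimension $133$. Its smooth
locus is simply connected. It is terminal and analytically $\Q$-factorial, so its germ has
no crepant resolution.

In case (a), the normalization of the closure of any stratum has quotient singularities,
and $M$ does not. In cases (b) and (c), all singularities in codimension two are of type
$A$; see \cite{MOV} for (c).

In case (d), the singular locus of a product of two singular germs is reducible, so we may
assume that the Lie algebra is simple. If it is exceptional, the singularities $D_k$ with
$k\geq10$ do not occur \cite{FJLS}. If it is classical, each minimal degeneration is either
a surface or the closure of the minimal orbit in a classical simple Lie algebra \cite{KP}.
None of these algebras has dimension $133$, so $M$ does not occur.

In case (e), every germ is the germ at the origin of the variety $\gM(a)$ of semisimple
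modules of dimension vector $a$ over some preprojective algebra \cite{CB}. Its strata are
given by the dimension vectors $b_i$ and the multiplicities of the simple summands
\cite{BS}. The closure of a stratum is the image of a finite map from the normal variety
$\prod\gM(b_i)$. Only the origin is mapped to the origin. After rescaling the forms on the
factors, this map respects the symplectic forms.

Suppose that such a closure has the germ of $M\times\C^{l}$. Then the finite map is \'etale
in codimension one, and hence it is an isomorphism of germs, by simple connectedness. So
one factor $\gM(b)$ has exactly two strata and no crepant resolution. If $b$ is
indivisible, then $\gM(b)$ has a symplectic resolution \cite{BS}. Otherwise $b=kb'$, where
$k\geq2$ and $b'$ is indivisible. In that case there are infinitely many simple modules of
dimension vector $b'$ \cite[\S2]{BS}. Taking two different ones, $E$ and $E'$, we see that
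$E^{\oplus k}$ and $E^{\oplus(k-1)}\oplus E'$ lie in two different non-open strata. Both
cases are impossible.
\end{proof}

\section{Computation of the invariants}\label{computation}

\begin{proof}[Proof of Proposition~\ref{AU}]
We have $Z\cong V\times\C^2\times\C^{g-1}$, and $K$ acts on the first factor only. By
\eqref{VU},
\[
\C[Z]^U=Q[c,p_1,\dots,p_g,f_1,f_3,x,y]\big/\big(f_3^2-cf_1^2-n,\ \ x^2-cy^2-p(c)\big).
\]
The algebra $A^U$ is the kernel of $\xi$ on this domain. Denote by $A'$ the algebra on the
right-hand side of the proposition. The identity
\[
w'^2-cw^2=(f_3^2-cf_1^2)(x^2-cy^2)
\]
gives a homomorphism $\phi:A'\to A^U$.

\medskip
\noindent{\bf Step 1: $\phi$ becomes an isomorphism when $c$ is inverted.}
This can be checked after adjoining $u=\sqrt c$. Put
$Q'=Q[u^{\pm1},p_1,\dots,p_g]$ and
\[
F_\pm=f_3\pm uf_1,\qquad z_\pm=x\pm uy,\qquad W_\pm=F_\pm z_\pm=w'\pm uw .
\]
The ring $\C[Z]^U$ becomes
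\[
Q'[F_+,F_-,z_+,z_-]\big/\big(F_+F_--n,\ \ z_+z_--p(u^2)\big).
\]
For $i\in\Z$, write $F^{(i)}=F_+^i$ if $i\geq0$, and $F^{(i)}=F_-^{-i}$ otherwise. Define
$z^{(i)}$ and $W^{(i)}$ in the same way. The products $F^{(i)}z^{(j)}$ form a basis of this
ring over $Q'$. The derivation $\xi$ is $Q'$-linear, with $\xi(F_\pm)=\pm uF_\pm$ and
$\xi(z_\pm)=\mp uz_\pm$. So it multiplies $F^{(i)}z^{(j)}$ by $(i-j)u$, and the elements
$W^{(i)}$ form a basis of its kernel. The algebra $A'$ becomes
$Q'[W_+,W_-]/(W_+W_--p(u^2)n)$, which has the same basis.

The element $c$ is not a zero divisor in $A'$. Therefore $\phi$ is injective.

\medskip
\noindent{\bf Step 2: the map $A'/cA'\to\C[Z]^U/c\,\C[Z]^U$ is injective.}
The algebra
\[
A'/cA'=Q[p_1,\dots,p_g,w,w']/(w'^2-p_gn)
\]
is a domain, since $p_gn$ is not a square. So it is enough to lift each point of its
spectrum with $n\neq0$. Choose $f_3$ with $f_3^2=n$, and put $f_1=0$, $x=w'/f_3$,
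$y=w/f_3$. Then $x^2=p_g$. Hence this is a point of the spectrum of
$\C[Z]^U/c\,\C[Z]^U$, and it has the given values of $w$ and $w'$.

\medskip
\noindent{\bf Step 3: $\phi$ is surjective.}
Let $a\in A^U$. By Step 1, there is a smallest $k\geq0$ such that $c^ka\in A'$. If $k>0$,
then $c^ka$ vanishes in $\C[Z]^U/c\,\C[Z]^U$. By Step 2, $c^ka\in cA'$. Since $\C[Z]$ is a
domain, this gives $c^{k-1}a\in A'$, a contradiction. Thus $k=0$ and $a\in A'$.
\end{proof}

\end{document}
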